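\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Fut}{\operatorname{Fut}}

\begin{document}
\title{Semistability at infinity for solvable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every finitely presented solvable group, and more generally every finitely presented elementary amenable group, is semistable at infinity. We also show that $H^{2}(G;\Z G)$ vanishes for such a group unless it is virtually a solvable Baumslag--Solitar group. As in the Guilbault--Moran theory of coarse $\mathcal{Z}$-boundaries, we work on spaces where the group need not act geometrically, and the conclusions pass to its whole quasi-isometry class. One consequence is that every elementary amenable $2$-knot group is virtually torsion-free.
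\end{abstract}
\maketitle

It has been asked since the early 1980s whether all finitely presented groups are semistable at infinity. Solvable groups were among the first to be examined, but as far as we know the question has stayed open for them. Here we settle that case. Write $BS(1,m)=\langle a,s\mid s^{-1}as=a^{m}\rangle$, so that $BS(1,1)=\Z^{2}$.

\begin{theorem}\label{main}
Every finitely presented elementary amenable group $G$, and in particular every finitely presented solvable group, is semistable at infinity. Moreover, $H^{2}(G;\Z G)\neq0$ if and only if $G$ has a finite index subgroup isomorphic to $BS(1,m)$ for some $m\geq1$.
\end{theorem}

\noindent No restriction is placed on torsion or on derived length. The proof of semistability uses little about $G$ beyond one metabelian quotient of a finite index subgroup and the absence of nonabelian free subgroups, so it applies more widely.

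\section{Introduction}

A finitely presented group $G$ is \emph{semistable at infinity} if any two proper rays in its Cayley $2$-complex that determine the same end are properly homotopic. For a one-ended group, this makes the fundamental group at infinity independent of the base ray. It also implies that $H^{2}(G;\Z G)$ is free abelian \cite{GeMi85}. Whether the latter always holds is a question usually attributed to Hopf. See \cite{Geo08} for background.

The closest earlier results are due to Mihalik, who proved semistability for a finitely presented group $G$ in each of these cases:

\begin{itemize}
\item[i)] $G$ has an infinite, finitely generated normal subgroup of infinite index \cite{Mih83};
\item[ii)] $G$ is an ascending HNN extension of an infinite, finitely presented group $J$, and here $G$ is even simply connected at infinity if $J$ is one-ended \cite{Mih85};
\item[iii)] $G$ is solvable and the last nontrivial term of its derived series contains an element of infinite order (see \cite{Mih86}, \cite{Mih87});
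\item[iv)] $G$ is virtually metanilpotent \cite{Mih96};
\item[v)] $G$ is an ascending HNN extension, of bounded depth, of a finitely generated group \cite{Mih17}.
\end{itemize}

\noindent We will use i) and ii). The list leaves the following unanswered.\medskip

\noindent\textbf{Question A.} \emph{Is every finitely presented solvable group semistable at infinity?}\medskip

By a theorem of Bieri and Strebel \cite{BiSt78}, an infinite finitely presented solvable group is virtually an ascending HNN extension of a finitely generated group $J$. Its Cayley complex therefore carries an upward flow, which takes a loop to infinity in the complement of a compact set $C$ unless the loop crosses the shadow of $C$. When $J$ is infinitely presented, it is not clear how to get a loop out of that shadow. For this reason such extensions have been proposed as a source of counterexamples to semistability \cite{GGM20}, \cite{Mih17}.

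Our approach shares a feature with Guilbault and Moran's work on coarse $\mathcal{Z}$-boundaries \cite{GuMo23}: a group can be studied through a model and a boundary that do not come from a geometric action of that group, provided there is uniform control. Here this occurs twice. First, we replace the Cayley complex of $G$ by that of a well-chosen finite index subgroup, on which $G$ has only a coarse near-action. Second, we map this complex to hyperbolic $3$-space and borrow the boundary of that model geometry. The control condition at the boundary forces shadows to be thin.

Unlike the maps in \cite{GuMo23}, the map to hyperbolic space is not proper, and its fibers need a separate argument. A thin shadow that could not be avoided would produce an action on a tree, and from it a free subgroup. This step is modeled on the way Bieri and Strebel \cite{BiSt80} show that one of two opposite half-spaces is connected. The upward flow comes from \cite{Mih85}. The outcome is the following.

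\begin{theorem}\label{semistable}
Let $G$ be a finitely presented group with no nonabelian free subgroup. If $G$ has an elementary amenable quotient that is not virtually cyclic, then $G$ is semistable at infinity.
\end{theorem}

For amenable groups, a count of von Neumann dimensions gives more.

\begin{theorem}\label{cohomology}
Let $G$ be a finitely presented amenable group with an elementary amenable quotient that is not virtually cyclic. Then either $H^{2}(G;\Z G)=0$, or $G$ is virtually $BS(1,m)$ for some $m\geq1$.
\end{theorem}

Section \ref{S:models} sets up the Cayley complex of an ascending HNN extension. Section \ref{S:expanding} introduces expanding characters and contains the tree argument. In Section \ref{S:shadow} we move loops past shadows. Section \ref{S:ea} supplies the algebra needed to deduce Theorem \ref{semistable}. In Section \ref{S:applications} we prove Theorems \ref{cohomology} and \ref{main} and apply them to coarse $\mathcal{Z}$-boundaries and $4$-manifolds. Section \ref{S:questions} lists what remains open.

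\section{Ascending HNN extensions and their models}\label{S:models}

We use the following standard criterion \cite{Mih83}. Let $X$ be a one-ended Cayley $2$-complex and $r$ a proper ray in $X$. Then $X$ is semistable if and only if:
\begin{itemize}
\item[($*$)] for each compact $C$ there is a compact $D$ such that, for each compact $E$, every loop in $X-D$ based far out on $r$ can be homotoped into $X-E$, by a homotopy in $X-C$ that slides the base point along $r$.
\end{itemize}

We are free to change models in the following sense.

\begin{proposition}\label{transfer}
Suppose a group $H$ admits a proper, cobounded coarse near-action on a Cayley graph of a finitely presented group $G$. Then $H$ is finitely presented, $H$ is semistable if and only if $G$ is, and $H^{2}(H;\Z H)\cong H^{2}(G;\Z G)$ as abelian groups. This applies, in particular, when $G$ has finite index in $H$.
\end{proposition}

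\begin{proof}
By the generalized \v{S}varc--Milnor theorem and its converse \cite[\S2]{GuMo23}, the hypothesis is equivalent to $H$ being finitely generated and quasi-isometric to $G$. Finite presentability, semistability, and $H^{2}$ with group ring coefficients are quasi-isometry invariants; see \cite{Bri93} and \cite[\S18.2]{Geo08}.
\end{proof}

\begin{definition}
An \emph{ascending triple} $(G,J,s)$ consists of a finitely presented group $G$, an infinite finitely generated subgroup $J$, and an element $s$, such that $G=\langle J,s\rangle$, $s^{-1}Js\leq J$, and there is a homomorphism $h:G\rightarrow\Z$ with $h(J)=0$ and $h(s)=1$. We call $h$ the \emph{height}, and write $\phi(j)=s^{-1}js$ and $\Gamma=\ker h$.
\end{definition}

Every element of $G$ has the form $s^{i}js^{-l}$ with $i,l\geq0$ and $j\in J$. So $G$ is the ascending HNN extension of $J$ along $\phi$, and $\Gamma$ is the increasing union of the groups $s^{i}Js^{-i}$. The group $G$ is not virtually cyclic. If it has no nonabelian free subgroup, then it is one-ended by Stallings' theorem.

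\begin{remark}\label{finiteindex}
If $J_{1}\leq J$ has finite index, $\phi(J_{1})\leq J_{1}$, and $k\geq1$, then $\langle J_{1},s^{k}\rangle$ has finite index in $G$. Indeed, each finite subset of $\Gamma$ lies in some $s^{ki}Js^{-ki}$, so $\bigcup_{i}s^{ki}J_{1}s^{-ki}$ has index at most $[J:J_{1}]$ in $\Gamma$. Thus $(\langle J_{1},s^{k}\rangle,J_{1},s^{k})$ is again an ascending triple.
\end{remark}

Fix a finite generating set $A$ of $J$, and for each $a\in A$ a word in $A$ representing $\phi(a)$. Let $K\geq1$ bound the lengths of these words. There is a finite set $\mathcal{R}$ of words in $A$ such that
\[
G=\langle A,s\mid\mathcal{R},\ as=s\phi(a)\ (a\in A)\rangle .
\]
Let $X$ be the Cayley $2$-complex, with vertex set $G$. Edges labeled by $A$ are \emph{horizontal} and edges labeled $s$ are \emph{vertical}. The \emph{vertical ray} from $g$ is $g,gs,gs^{2},\ldots$. The vertical ray from $1$ is our base ray.

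Each horizontal edge $[g,ga]$ is the bottom of one \emph{conjugation cell}, whose top is the path labeled $\phi(a)$ from $gs$ to $gas$. We write $X_{\geq k}$ and $X_{\leq k}$ for the full subcomplexes on the vertices of height $\geq k$ and $\leq k$. The normal form above shows that $X_{\geq k}$ is connected.

\begin{definition}
The \emph{future} $\Fut(g)$ of a vertex $g$ is the smallest subcomplex that contains the vertical ray from $g$, contains every horizontal edge meeting that ray, and contains the conjugation cell above each of its horizontal edges.
\end{definition}

The future of $g$ is connected, lies in $X_{\geq h(g)}$, and contains $\Fut(gs)$. Its vertices of height $h(g)+i$ are within distance $(K+1)(i+1)$ of $g$.

\begin{lemma}\label{flow}
Let $e$ be a horizontal edge at $g$, and let $n\geq h(g)$. Then $e$ can be homotoped within $\Fut(g)$ to a horizontal path of height $n$, with its endpoints moving up their vertical rays. Every edge loop in $X_{\geq k}$ can be homotoped within $X_{\geq k}$, with its vertices moving up their vertical rays, to a horizontal loop of any height not less than its own greatest height.
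\end{lemma}

\begin{proof}
Push across the conjugation cells, one height at a time.
\end{proof}

\section{Expanding characters and a borrowed boundary}\label{S:expanding}

\begin{definition}
An \emph{expanding character} of an ascending triple is a nonzero homomorphism $\chi:J\rightarrow\C$ such that $\chi\circ\phi=\mu\chi$ for some $\mu$ with $|\mu|>1$, and such that either
\begin{enumerate}
\item $\chi$ is real-valued and $\mu>1$ (the \emph{real case}), or
\item $\mu\notin\R$ (the \emph{complex case}).
\end{enumerate}
\end{definition}

Fix such a $\chi$ throughout this section. The real span $V$ of $\chi(A)$ is $\R$ in the real case and $\C$ in the complex case. Put $\ell=\max_{a\in A}|\chi(a)|$.

Let $j\in J$ act on $\C$ by $w\mapsto w+\chi(j)$, and let $s$ act by $w\mapsto\mu^{-1}w$. This defines an action of $G$. Let $N$ be its kernel, and set
\[
z(g)=g\cdot0\qquad\text{and}\qquad\zeta(g)=\mu^{h(g)}z(g).
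\]
Both functions take values in $V$. For $g,x\in G$ and $a\in A^{\pm1}$ we have
\begin{gather}
z(gx)=z(g)+\mu^{-h(g)}z(x),\label{eq:z}\\
\zeta(ga)=\zeta(g)+\chi(a),\qquad\zeta(gs)=\mu\,\zeta(g).\label{eq:zeta}
\end{gather}
In particular, $z$ is constant along vertical edges and restricts to a homomorphism on $\Gamma$ with kernel $N$. Two vertices have the same $h$ and $z$ exactly when they lie in the same coset of $N$.

\begin{remark}
The action on $\C$ extends to an isometric action on the upper half-space $\mathbb{H}^{3}$, with orbit map $g\mapsto(z(g),|\mu|^{-h(g)})$. The vertical ray from $g$ is sent toward the boundary point $z(g)$. In the language of \cite{GuMo23}, $\overline{\mathbb{H}^{3}}$ is a model $\mathcal{Z}$-geometry: sets of bounded diameter become small as they approach its boundary. Here they do so at a summable rate, which is the content of the next lemma.
\end{remark}

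\begin{lemma}[Futures are thin]\label{thin}
There is a constant $\lambda$ such that
\[
|z(y)-z(g)|\leq\lambda|\mu|^{-h(g)}
\]
for every $g\in G$ and every vertex $y$ of $\Fut(g)$.
\end{lemma}

\begin{proof}
A horizontal edge of height $k$ changes $z$ by at most $\ell|\mu|^{-k}$. A vertex of $\Fut(g)$ of height $k$ is within $K$ horizontal edges either of the vertical ray from $g$, or of $y's$ for some vertex $y'\in\Fut(g)$ of height $k-1$. By induction on $k$,
\[
|z(y)-z(g)|\leq K\ell\sum_{i\geq h(g)}|\mu|^{-i}.
\]
Take $\lambda=K\ell/(1-|\mu|^{-1})$.
\end{proof}

Let $X_{+}$ be the $1$-skeleton of $X_{\geq0}$. For $R>0$, let $U_{R}$ be the subgraph of $X_{+}$ spanned by the vertices with $|z|\leq R$, and let $T_{R}$ be the component of $U_{R}$ containing $1$. The complement of a subgraph of $X_{+}$ means the subgraph spanned by the remaining vertices. For $a\in A^{\pm1}$, the \emph{$a$-ray} from $x$ is $x,xa,xa^{2},\ldots$. If $\chi(a)\neq0$, then $|z|\rightarrow\infty$ along every $a$-ray.

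\begin{lemma}\label{toN}
Let $R>0$, let $a\in A^{\pm1}$ satisfy $\chi(a)\neq0$, and let $x$ be a vertex of $X_{+}$. For each sufficiently large $k$, there is a path in $X_{+}-U_{R}$ from $xa^{k}$ to a vertex of $Na^{k}$.
\end{lemma}

\begin{proof}
Put $p=z(xa^{k})$ and $q=z(a^{k})=k\chi(a)$. Both tend to infinity with $k$. Write $xa^{k}=s^{i}js^{-l}$ in normal form. Moving vertically upward takes both $xa^{k}$ and $a^{k}$ into the coset $s^{i}J$ without changing $z$. Let $\omega$ be a word in $A$ leading from the first of the resulting vertices to the second.

We claim that there is $d\in A^{\pm1}$, with $\chi(d)\neq0$, such that the Euclidean rays from $p$ and from $q$ in the direction $\mu^{-i}\chi(d)$ both miss the disk $\{|w|\leq R\}$. In the real case take $d=a$. In the complex case, two generators with $\R$-independent values give, with their inverses, four directions whose mutual angles do not depend on $i$. From a point far enough from the origin, at most one of these directions leads to the disk. So at most two directions are excluded, and the claim follows.

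Starting at $xa^{k}$, follow the path labeled $s^{l}d^{e}\omega d^{-e}s^{-i}$, where $e$ is large. It stays in $X_{+}-U_{R}$ and ends at a vertex with $h=0$ and $z=q$. That vertex lies in $Na^{k}$.
\end{proof}

The next proposition says that, in at least one horizontal direction, $T_{R}$ separates nothing.

\begin{proposition}\label{oneside}
Suppose $G$ has no nonabelian free subgroup, and let $R>0$. Then there are $a\in A^{\pm1}$ with $\chi(a)\neq0$ and a single component of $X_{+}-T_{R}$ that contains a tail of every $a$-ray in $X_{+}$.
\end{proposition}

\begin{proof}
Choose $a\in A$ with $\chi(a)\neq0$, and a positive power $b$ of $a$ with $|\chi(b)|>2R$. The group $L=\langle N,b\rangle\leq\Gamma$ acts on $X_{+}$. The graphs $b^{k}U_{R}$ are pairwise disjoint and $N$-invariant, and every $L$-translate of $T=T_{R}$ is a component of one of them. Hence two such translates are equal or disjoint, and the stabilizer in $L$ of each translate is contained in $N$.

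Collapse each $L$-translate of $T$ to a vertex, and discard loops and repeated edges. This gives a connected graph $\overline{X}$ with an $L$-action. Let $t$ be the image of $T$. Let $\mathcal{B}$ be the block tree of $\overline{X}$. Its vertices are the vertices of $\overline{X}$ and the blocks of $\overline{X}$ (maximal $2$-connected subgraphs and bridges), and each vertex of $\overline{X}$ is joined to the blocks containing it. Two vertices lie in the same component of $\overline{X}-t$ exactly when they lie in the same component of $\mathcal{B}-t$. We call the latter components the \emph{directions} at $t$.

We claim that, after possibly inverting $a$ and $b$, there is one direction at $t$ that contains $\nu b^{k}t$ for every $\nu\in N$ and all sufficiently large $k$ (depending on $\nu$).

This is clear if the translates of $t$ other than $t$ all lie in one direction. So assume that they occupy at least two. Then $t$ belongs to every nonempty $L$-invariant subtree. Otherwise all translates of $t$ would be at the same positive distance from that subtree, and those other than $t$ would all lie in the direction at $t$ pointing toward it.

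A group with no nonabelian free subgroup, acting on a tree without inversions, fixes a vertex, fixes an end, or preserves a line \cite{PaVa91}. The group $L$ fixes no vertex, since that vertex would be $t$, whereas $bt\neq t$. Suppose $L$ preserves a line and some $g\in L$ reverses it. Then $b^{2}gb^{2}g^{-1}$ fixes the line pointwise, and so fixes $t$. This is impossible, because $z(b^{2}gb^{2}g^{-1})=4\chi(b)\neq0$. Therefore $L$ fixes an end $\xi$.

Some translate $gt\neq t$ lies in a direction at $t$ other than that of $\xi$. Then the ray $[gt,\xi)$ passes through $t$, so the vertices $g^{-k}t$ move along this ray toward $\xi$. If $b$ were elliptic, it would fix a subray, and hence a translate of $t$. But $b\notin N$. So $b$ is hyperbolic, and $\xi$ is an end of its axis. After inverting $a$ and $b$ if necessary, $b^{k}t\rightarrow\xi$. Then $\nu b^{k}t\rightarrow\nu\xi=\xi$ for every $\nu\in N$, which proves the claim.

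It follows that one component of $X_{+}-T$ contains a tail of the $a$-ray from each $\nu\in N$. That component contains $\nu a^{k}$ whenever $k|\chi(a)|>R$, because the $a$-ray from such a vertex misses $U_{R}$. Lemma \ref{toN} now gives the conclusion for every $a$-ray in $X_{+}$.
\end{proof}

\section{Moving loops past a shadow}\label{S:shadow}

\begin{theorem}\label{push}
Let $(G,J,s)$ be an ascending triple with an expanding character whose kernel is infinite. Suppose $G$ has no nonabelian free subgroup. Let $C\subset X$ be a finite connected subcomplex, and let $n$ exceed the heights of its vertices. Then there is a compact $D\supseteq C$ such that every loop in $X-D$ based at $s^{k}$, with $k\geq n$, is homotopic in $X-C$, relative to its base point, to a loop in $X_{\geq n}$.
\end{theorem}

\begin{proof}
After translating by a power of $s$, we may assume $C\subseteq X_{\geq0}$.\medskip

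\noindent\emph{Step 1. The shadow.} Let
\[
S=\{g\in G\mid\Fut(g)\cap C\neq\varnothing\}
\]
and put $R=3\lambda+\operatorname{diam}z(C^{(0)})$. The set $S$ has three properties.
\begin{itemize}
\item[(S1)] $Ss^{-1}\subseteq S$. Also, $S$ has finitely many vertices of each height, and none of height $\geq n$.
\item[(S2)] $|\zeta|$ is bounded on the vertices of $S$ of height $\leq0$.
\item[(S3)] If $v\in S$ and $h(v)\leq0$, then $v^{-1}S\cap X_{+}\subseteq T_{R}$.
\end{itemize}
Property (S1) follows from the remarks after the definition of a future. For (S2), Lemma \ref{thin} gives $|\zeta(v)|\leq\lambda+\max_{C^{(0)}}|z|$.

For (S3), let $g\in S$ with $h(g)\geq h(v)$. The complex $\Fut(v)\cup C\cup\Fut(g)$ is connected and lies in $X_{\geq h(v)}$. By \eqref{eq:z} and Lemma \ref{thin}, each of its vertices $y$ satisfies
\[
|z(v^{-1}y)|=|\mu|^{h(v)}|z(y)-z(v)|\leq\lambda+\operatorname{diam}z(C^{(0)})+2\lambda=R.
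\]
So $v^{-1}g$ is joined to $1$ in $U_{R}$.

Let $a$ be the generator that Proposition \ref{oneside} provides for this $R$. Choose $\kappa$ strictly larger than the bound in (S2). Since $\chi(A)$ spans $V$, we may take $\kappa$ so large that, for some $\epsilon>0$,
\begin{equation}\label{eq:inward}
\min_{d\in A^{\pm1}}|w+\chi(d)|\leq|w|-\epsilon\qquad\text{for all }w\in V\text{ with }|w|\geq\kappa.
\end{equation}
By \eqref{eq:zeta}, for any $\beta>0$,
\begin{equation}\label{eq:reach}
h(u)\leq0,\quad|\zeta(u)|\leq\beta,\quad ua^{j}\in S\quad\Longrightarrow\quad |j|\leq\frac{\beta+\kappa}{|\chi(a)|}.
\end{equation}
In particular, at each negative height only finitely many vertices with $|\zeta|\leq\beta$ have an $a$-ray that meets $S$.\medskip

\noindent\emph{Step 2. Two ways to lift a vertex.} Let $W$ be the unbounded component of $X-C$. It contains $X_{\geq n}$, $X_{\leq-1}$, and all vertices outside $S$. Let $\widehat{W}\rightarrow W$ be the covering corresponding to the image of $\pi_{1}(X_{\geq n},s^{n})$. The inclusion of $X_{\geq n}$ has a base point preserving lift $\sigma$.

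Given chosen lifts of some vertices, we call the choice \emph{compatible} with an edge if that edge has a lift joining the chosen lifts of its endpoints. Our aim is to extend $\sigma$ to a choice that is compatible with all but finitely many edges.

The vertical ray from a vertex $u\notin S$ misses $C$. Define $\sigma(u)$ to be the initial point of the lift of this ray that agrees with $\sigma$ over $X_{\geq n}$. Then $\sigma$ is compatible with every edge whose endpoints lie outside $S$. For vertical edges this is immediate, and for horizontal edges it follows from Lemma \ref{flow}.

The $a$-ray from a vertex $u$ of negative height also misses $C$. By (S1), it eventually stays outside $S$. Define $\tau(u)$ to be the initial point of the lift of this ray that eventually agrees with $\sigma$. If the entire $a$-ray from $u$ misses $S$, then $\tau(u)=\sigma(u)$.\medskip

\noindent\emph{Step 3. For each $\beta>0$ there is an integer $n(\beta)\geq1$ such that $\tau$ is compatible with every edge whose endpoints satisfy $h\leq-n(\beta)$ and $|\zeta|\leq\beta$.}

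Let $[u,u']$ be an edge whose endpoints have negative height and $|\zeta|\leq\beta$, with $h(u)\leq h(u')$. If both $a$-rays miss $S$, then $\tau=\sigma$ at both endpoints and we are done. Otherwise, \eqref{eq:reach} and the inclusion $Ss^{-1}\subseteq S$ give a vertex $v\in S$ with $h(v)=h(u)$, within distance $2+(\beta+\kappa)/|\chi(a)|$ of $u$. Thus $v^{-1}[u,u']$ belongs to a finite set $\mathcal{E}$ of edges of $X_{+}$ that depends only on $\beta$.

For each $[x,y]\in\mathcal{E}$, use Proposition \ref{oneside} to choose $k\geq0$ such that the $a$-rays from $xa^{k}$ and $ya^{k}$ miss $T_{R}$, together with a path in $X_{+}-T_{R}$ from $xa^{k}$ to $ya^{k}$. This path, the edge $[x,y]$, and the two segments labeled $a^{k}$ form a loop. Choose a singular disk in $X$ that it bounds. There are finitely many disks, so we may choose $n(\beta)$ such that their translates by any $v$ with $h(v)\leq-n(\beta)$ lie in $X_{\leq-1}$.

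Now suppose $h(u)\leq-n(\beta)$, and translate the data for $[x,y]=v^{-1}[u,u']$ by $v$. By (S3), the translated path and the $a$-rays from $ua^{k}$ and $u'a^{k}$ all miss $S$. So the lifts of the two segments starting at $\tau(u)$ and $\tau(u')$ end at $\sigma(ua^{k})$ and $\sigma(u'a^{k})$, and a lift of the translated path joins these two points. The translated disk lies in $W$, so its boundary lifts to a loop. Hence $\tau$ is compatible with $[u,u']$.\medskip

\noindent\emph{Step 4. The two lifts agree on a collar.} Put $\beta_{0}=|\mu|(\kappa+\ell)$ and $n_{0}=n(\beta_{0})$. The \emph{collar} is the set of vertices with $h\leq-n_{0}$ and $\kappa\leq|\zeta|\leq\beta_{0}$.

Both $\sigma$ and $\tau$ are defined at a vertex with $h<0$ and $|\zeta|\geq\kappa$. Call such a vertex \emph{bad} if they differ there. By Step 3 and uniqueness of path lifting, badness is constant along any edge path on which $h\leq-n(\beta)$ and $\kappa\leq|\zeta|\leq\beta$. The $a$-ray from a bad vertex meets $S$. So the number $M$ of bad collar vertices of height $-n_{0}$ is finite.

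We first show that each coset of $N$ in the collar contains at most $M$ bad vertices. Starting at a collar vertex, use \eqref{eq:inward} to move horizontally until $\kappa\leq|\zeta|\leq\kappa+\ell$. If the height is less than $-n_{0}$, move up one vertical edge and repeat. By \eqref{eq:zeta}, this path stays in the collar, and it ends at height $-n_{0}$. The same label can be used from every vertex of a given coset of $N$, since those vertices share $h$ and $\zeta$. Right multiplication by this label injects the bad vertices of the coset into the bad collar vertices of height $-n_{0}$.

Next we show that a bad collar vertex of very negative height would force more than $M$ bad vertices into its coset. Since $\ker\chi$ is infinite, we may choose distinct $\nu_{0},\ldots,\nu_{M}\in\ker\chi$, represented by words in $A$ of length at most $p$. Choose an integer $q$ with $q|\chi(a)|\geq\kappa+p\ell$. Put
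\[
\beta_{1}=\beta_{0}+(p+q)\ell\qquad\text{and}\qquad n_{1}=\max\{n_{0},n(\beta_{1})\}.
\]
Let $u$ be a collar vertex with $h(u)\leq-n_{1}$. Choose $d=a^{\pm1}$ so that $\operatorname{Re}\bigl(\overline{\zeta(u)}\chi(d)\bigr)\geq0$. Then
\[
|\zeta(ud^{j})|\geq\max\{\kappa,\ j|\chi(a)|\}\qquad\text{for all }j\geq0.
\]
It follows that $\kappa\leq|\zeta|\leq\beta_{1}$ along the horizontal path from $u$ labeled $d^{q}\nu_{i}d^{-q}$. The endpoints of these paths are $M+1$ distinct vertices of $uN=Nu$. If $u$ were bad, all of them would be bad, contrary to the previous paragraph. So $\sigma=\tau$ at every collar vertex of height $\leq-n_{1}$.\medskip

\noindent\emph{Step 5. Patching.} Call a vertex \emph{inner} if $h\leq-n_{1}$ and $|\zeta|<\kappa$. Define $\sigma'=\tau$ at inner vertices, and $\sigma'=\sigma$ at all other vertices outside $S$. By (S1) and (S2), $\sigma'$ is defined at all but finitely many vertices. Consider an edge at whose endpoints it is defined.
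\begin{itemize}
\item If neither endpoint is inner, then $\sigma'$ is compatible with the edge by Step 2.
\item Suppose one endpoint is inner and both have height $\leq-n_{1}$. By \eqref{eq:zeta}, the other endpoint is inner or lies in the collar. So $\sigma'=\tau$ at both endpoints by Step 4, and Step 3 gives compatibility.
\item The remaining edges have the form $[u,us]$, with $u$ inner of height $-n_{1}$. For all but finitely many such $u$, the $a$-ray from $u$ misses $S$. Then $\sigma'=\sigma$ at both endpoints, and Step 2 applies.
\end{itemize}

Let $D_{0}\supseteq C$ be a finite subcomplex containing the exceptional vertices and edges. Let $D$ be the union of the closed cells that meet $D_{0}$. A loop in $X-D$ based at $s^{k}$, with $k\geq n$, is homotopic in $X-D_{0}$ to an edge loop. This edge loop lifts to a loop at $\sigma'(s^{k})=\sigma(s^{k})$. By the definition of $\widehat{W}$, it is homotopic in $W$ to a loop in $X_{\geq n}$.
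\end{proof}

\begin{corollary}\label{expandingcase}
If $(G,J,s)$ is an ascending triple with an expanding character, and $G$ has no nonabelian free subgroup, then $G$ is semistable at infinity.
\end{corollary}

\begin{proof}
If the character has infinite kernel, Theorem \ref{push} and Lemma \ref{flow} give ($*$). If it has finite kernel, then $J$ is an extension of a finite group by a finitely generated abelian group. So $J$ is finitely presented, and result ii) of the Introduction applies.
\end{proof}

\begin{example}
Theorem \ref{push} needs both the hypothesis on the kernel and the hypothesis on free subgroups. Let $J$ be free of rank $1$ or $2$, let $\phi$ square each generator, and let $\chi$ send each generator to $1$. With $\mathcal{R}=\varnothing$, the complex $X_{\geq n}$ is simply connected. The conclusion of the theorem would then make $G$ simply connected at infinity. But $G$ has a finite $2$-dimensional classifying space and is not free, so $H^{2}(G;\Z G)\neq0$.
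\end{example}

\section{Elementary amenable groups}\label{S:ea}

We use the description of elementary amenable groups in \cite[\S3]{KLM88}. Let $\mathfrak{X}_{0}$ consist of the trivial group. Let $\mathfrak{X}_{\alpha+1}$ consist of the groups having a normal subgroup that is locally in $\mathfrak{X}_{\alpha}$, with finitely generated virtually abelian quotient. At limit ordinals, take unions. Each $\mathfrak{X}_{\alpha}$ is closed under subgroups, and a group is elementary amenable exactly when it lies in some $\mathfrak{X}_{\alpha}$.

\begin{lemma}\label{notnilpotent}
Let $J$ be an infinite, finitely generated, elementary amenable group, and let $\phi:J\rightarrow J$ be an injective homomorphism. Then $J$ has a finite index subgroup $J_{1}$ such that $\phi(J_{1})\leq J_{1}$ and $\phi$ is not nilpotent on $H_{1}(J_{1};\Q)$.
\end{lemma}

\begin{proof}
Let $\alpha$ be least such that some finite index subgroup $J'$ of $J$ lies in $\mathfrak{X}_{\alpha}$. Then $\alpha$ is neither $0$ nor a limit ordinal. After shrinking $J'$, there is a normal subgroup $P$ of $J'$ that is locally in $\mathfrak{X}_{\alpha-1}$, with $J'/P$ free abelian.

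Let $J_{1}$ be the intersection of all subgroups of $J$ of index at most $[J:J']$. It has finite index, and every endomorphism of $J$ maps it into itself. If $\phi^{k}$ were zero on $H_{1}(J_{1};\Q)$, then $\phi^{k}(J_{1})$ would map trivially to $J'/P$. So $J_{1}\cong\phi^{k}(J_{1})$ would be isomorphic to a finitely generated subgroup of $P$, and would lie in $\mathfrak{X}_{\alpha-1}$. This contradicts the choice of $\alpha$.
\end{proof}

We also need two known facts about a finitely presented group $G$ with no nonabelian free subgroup.
\begin{itemize}
\item If $h:G\rightarrow\Z$ is onto then, after possibly replacing $h$ by $-h$, the group $G$ is an ascending HNN extension with finitely generated base $J\leq\ker h$ and stable letter $s$, where $h(s)=1$ and $s^{-1}Js\leq J$ \cite{BiSt78}.
\item If $H_{1}(G;\Q)$ has dimension at least $2$, then $G$ has a finitely generated normal subgroup with infinite cyclic quotient \cite[Theorem D]{BNS87}.
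\end{itemize}

\begin{proposition}\label{dichotomy}
Let $G$ be as in Theorem \ref{semistable}. Then there is an ascending triple $(G_{1},J,s)$, with $G_{1}$ of finite index in $G$, such that either
\begin{itemize}
\item[(a)] $\phi(J)=J$, or
\item[(b)] the triple has an expanding character.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\overline{G}$ be an elementary amenable quotient that is not virtually cyclic. Lemma \ref{notnilpotent}, applied to the identity of $\overline{G}$, shows that a finite index subgroup of $\overline{G}$ maps onto $\Z$. So we may assume there is an epimorphism $h:G\rightarrow\Z$ that factors through $\overline{G}$. The first fact above provides $J$ and $s$.

The image $\overline{J}$ of $J$ is infinite. Otherwise the kernel of $\overline{G}\rightarrow\Z$ would be an increasing union of finite groups of equal order, and $\overline{G}$ would be virtually cyclic. Apply Lemma \ref{notnilpotent} to $\overline{J}$ and conjugation by the image of $s$, and pull the resulting subgroup back to $J$. By Remark \ref{finiteindex}, we may now assume that $\phi$ is not nilpotent on $H_{1}(J;\Q)$.

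The action of $\phi$ on $\operatorname{Hom}(J,\Z)$ is thus given by an integer matrix with a nonzero eigenvalue. Suppose some eigenvalue $\mu$ has $|\mu|>1$, and let $\chi\in\operatorname{Hom}(J,\C)$ be an eigenvector. If $\mu$ is real, choose $\chi$ real and replace $s$ by $s^{2}$. In either case we obtain (b).

Otherwise, Kronecker's theorem shows that every nonzero eigenvalue is a root of unity. Then some $\phi^{k}$, with $k\geq1$, fixes a nonzero element of $\operatorname{Hom}(J,\Z)$. So $G_{1}=\langle J,s^{k}\rangle$ has first Betti number at least $2$. The second fact above gives a finitely generated normal subgroup of $G_{1}$, necessarily infinite, with quotient $\Z$. Taking it as the base of a new triple gives (a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{semistable}]
Let $G_{1}$ be given by Proposition \ref{dichotomy}. In case (a) it is semistable by result i) of the Introduction, and in case (b) by Corollary \ref{expandingcase}. Proposition \ref{transfer} carries the conclusion to $G$.
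\end{proof}

\section{Further applications}\label{S:applications}

\subsection{Second cohomology with group ring coefficients}

The elements of $H^{2}(G;\Z G)$ are represented by the finitely supported $2$-cochains on $X$ that vanish on all $2$-cycles, modulo coboundaries of finitely supported $1$-cochains. Since $H_{1}(X)=0$, each such $2$-cochain equals $\delta c$ for some integral $1$-cochain $c$, possibly of infinite support. So $H^{2}(G;\Z G)=0$ provided that:
\begin{itemize}
\item[($**$)] whenever $\delta c$ has finite support, there is a $0$-cochain $p$ such that $c-\delta p$ has finite support.
\end{itemize}

When $\phi(J)=J$, choose a word $\psi(a)$ representing $\phi^{-1}(a)$ for each $a\in A$, and add the relators $a^{-1}\phi(\psi(a))$ to $\mathcal{R}$. An edge labeled $a$ can then be pushed across such a relator and down through a row of conjugation cells. So in this case loops in $X_{\leq k}$ can be pushed downward, just as Lemma \ref{flow} pushes loops upward.

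\begin{lemma}\label{dimension}
Let $(G,J,s)$ be an ascending triple with $G$ amenable. Let $c$ be a $1$-cochain on $X$ such that $\delta c$ has finite support and vanishes on $X_{\geq n}$. Then $c$ vanishes on every $1$-cycle in $X_{\geq n}$. If $\phi(J)=J$, the same holds with $X_{\leq-n}$ in place of $X_{\geq n}$.
\end{lemma}

\begin{proof}
For a $\C\Gamma$-module $M$, let $\dim M$ denote the von Neumann dimension of $\mathcal{N}(\Gamma)\otimes_{\C\Gamma}M$. We use the following properties from \cite[Theorems 6.7 and 6.37]{Luc02}. The first is where amenability of $\Gamma$ enters.
\begin{itemize}
\item $\dim$ is additive on short exact sequences, and $\dim\C\Gamma=1$.
\item The dimension of an increasing union is the supremum of the dimensions of its terms.
\item A module of dimension $0$ has no nonzero homomorphism to $\C\Gamma$.
\end{itemize}

Put $M_{k}=H_{1}(X_{\geq k};\C)$. By Lemma \ref{flow}, $M_{k}$ is the increasing union, over $j\geq k$, of the images of the modules of horizontal $1$-cycles of height $j$. Each of those modules embeds in $(\C\Gamma)^{A}$. Hence $\dim M_{k}\leq|A|$. Translation by $s$ identifies $M_{k}$ with $M_{k+1}$, up to an automorphism of $\Gamma$, so $\dim M_{k}$ does not depend on $k$.

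For $k\leq n$, the map $M_{n}\rightarrow M_{k}$ is onto, again by Lemma \ref{flow}. Its kernel therefore has dimension $0$. Since $X$ is simply connected, these kernels exhaust $M_{n}$ as $k\rightarrow-\infty$. Thus $\dim M_{n}=0$.

Now consider the assignment
\[
[\gamma]\longmapsto\sum_{g\in\Gamma}c(g^{-1}\gamma)\,g.
\]
The sum is finite, since $\gamma$ bounds a finite $2$-chain in $X$ and $\delta c$ has finite support. It depends only on $[\gamma]\in M_{n}$, since $\delta c$ vanishes on $X_{\geq n}$. So it defines a homomorphism $M_{n}\rightarrow\C\Gamma$, which must be zero. In particular, $c(\gamma)=0$. The last assertion is proved in the same way, pushing downward.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cohomology}]
By Propositions \ref{transfer} and \ref{dichotomy}, we may assume that $(G,J,s)$ is an ascending triple satisfying (a) or (b). Being infinite and amenable, $J$ has one or two ends.

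Suppose $J$ has two ends. Intersecting all subgroups up to a suitable index gives an infinite cyclic subgroup $J_{1}$ of finite index with $\phi(J_{1})\leq J_{1}$. Then $\langle J_{1},s^{2}\rangle\cong BS(1,m)$ for some $m\geq1$, and this subgroup has finite index by Remark \ref{finiteindex}.

Suppose from now on that $J$ is one-ended. If (b) holds with $\ker\chi$ finite, then $J$ is finitely presented. So $G$ is simply connected at infinity by result ii), and $H^{2}(G;\Z G)=0$. In the remaining cases we verify ($**$). Given $c$, choose a finite connected subcomplex $C$ containing the support of $\delta c$, and choose $n$ so that the heights in $C$ lie strictly between $-n$ and $n$.

Suppose (b) holds with $\ker\chi$ infinite. Let $D$ be given by Theorem \ref{push}, and let $Y$ be the infinite component of the graph formed by the edges that miss $D$. Edge loops that are homotopic in $X-C$ have the same value under $c$. So Theorem \ref{push} and Lemma \ref{dimension} show that $c$ vanishes on every loop in $Y$. Hence $c=\delta p$ on $Y$ for some $p$. Since $Y$ contains all but finitely many edges, ($**$) follows.

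Finally, suppose (a) holds. By Lemma \ref{dimension}, $c$ vanishes on the $1$-cycles of $X_{\geq n}$ and of $X_{\leq-n}$. After subtracting a coboundary, we may assume that $c$ vanishes on $X_{\geq n}$ and on all vertical edges. Then $c$ has equal values on the bottom and top of every conjugation cell not in $C$. By downward induction, $c$ has finite support at each height.

The horizontal edges of a given height form a copy of the Cayley graph of $J$. At each height $\leq-n$, the cochain $c$ vanishes on the cycles of this graph, so there it equals $\delta p$ for some $p$. Because $J$ is one-ended, we may choose $p$ to have finite support at each such height. At a fixed height below $-n$, the conjugation cells show that $p(us)-p(u)$ does not depend on $u$. It is zero for almost all $u$, and hence for all $u$. So $c=\delta p$ on $X_{\leq-n}$. Extend $p$ by zero to the remaining vertices. Then $c-\delta p$ has finite support.
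\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
A virtually cyclic group is semistable and has $H^{2}(G;\Z G)=0$. For every other $G$, apply Theorems \ref{semistable} and \ref{cohomology}, with $G$ as its own quotient. Conversely, $BS(1,m)$ has a finite classifying space and cohomological dimension $2$. So its second cohomology with group ring coefficients is nonzero, and the same holds for any group containing it with finite index.
\end{proof}

\subsection{Coarse $\mathcal{Z}$-boundaries}

\begin{corollary}
Let $H$ be quasi-isometric to a finitely presented elementary amenable group $G$. Then $H$ is semistable at infinity. If $Z$ is a coarse $\mathcal{Z}$-boundary for $H$, then $\check{H}^{1}(Z;\Z)\neq0$ if and only if $G$ is virtually $BS(1,m)$ for some $m\geq1$.
\end{corollary}

\begin{proof}
By \cite[\S6.1]{GuMo23}, $\check{H}^{1}(Z;\Z)\cong H^{2}(H;\Z H)$. Apply Proposition \ref{transfer} and Theorem \ref{main}.
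\end{proof}

\subsection{Four-manifolds and $2$-knots}

Hillman \cite{Hil02} obtains conclusions of the following kind under additional hypotheses, such as the absence of infinite locally finite normal subgroups.

\begin{corollary}
Let $M$ be a closed connected $4$-manifold with Euler characteristic $0$ and elementary amenable fundamental group $\pi$. Then $M$ is aspherical, or $\pi$ is virtually $\Z$, or $\pi$ is virtually $BS(1,m)$ for some $m\geq1$. In particular, every elementary amenable $2$-knot group is virtually torsion-free.
\end{corollary}

\begin{proof}
A closed $4$-manifold with finite fundamental group has positive Euler characteristic, so $\pi$ is infinite. Hence its first $L^{2}$-Betti number vanishes \cite{ChGr86}. If neither of the last two alternatives holds, then $\pi$ is one-ended, and Theorem \ref{main} gives $H^{i}(\pi;\Z\pi)=0$ for $i\leq2$. A closed $4$-manifold of Euler characteristic $0$ whose group has these vanishing properties is aspherical; see \cite{Eck94} and \cite[Chapter 3]{Hil02}.

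In all three cases $\pi$ is virtually torsion-free. Surgery on a $2$-knot in $S^{4}$ gives a closed $4$-manifold of Euler characteristic $0$ whose fundamental group is the knot group.
\end{proof}

\section{Open questions}\label{S:questions}

Lemma \ref{dimension} is a statement about homology, and we have not proved its analog for fundamental groups.

\begin{question}
Let $G$ be a one-ended, finitely presented, elementary amenable group that is not virtually $BS(1,m)$. Is $G$ simply connected at infinity?
\end{question}

In Theorem \ref{semistable}, elementary amenability served only to produce a map onto $\Z$ and a nonzero eigenvalue of $\phi$. Without such an eigenvalue, we have no boundary in which futures are thin.

\begin{question}
Suppose a finitely presented group maps onto $\Z$ and has no nonabelian free subgroup. Must it be semistable at infinity?
\end{question}

\begin{question}
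Is every finitely presented amenable group semistable at infinity? If $H^{2}(G;\Z G)\neq0$ for such a group, must it be virtually $BS(1,m)$?
\end{question}

\end{document}
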